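\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}\newcommand{\LL}{\mathbb L}
\newcommand{\cA}{\mathcal A}\newcommand{\cK}{\mathcal K}
\newcommand{\sD}{\mathscr D}\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\ind}{ind}\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[The monodromy conjecture for sums of arrangements]{The Strong Monodromy Conjecture with multiplicities for general sums of products of linear forms}
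\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Davis--Yang and Wu proved the Strong Monodromy Conjecture for a product of linear forms. We prove its topological version, with multiplicities, for a general linear combination of any given products of linear forms, and for tuples of such polynomials: the zeta function becomes a polynomial after multiplication by any element of the Bernstein--Sato ideal. We deduce the same for every ideal generated by products of linear forms, and for the output of any arithmetic circuit whose multiplication gates are rescaled by general constants.
\end{abstract}
\maketitle

\section{Introduction}

In this paper, we extend the topological part of the main theorem of Davis and Yang \cite{DY} in two ways. We replace a single product of linear forms by a general member of a linear system spanned by such products, and we bound the order of each pole by its multiplicity as a Bernstein--Sato root.

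\subsection{The Strong Monodromy Conjecture with multiplicities}

Let $F=(f_1,\dots,f_p)$ be nonzero polynomials on $X=\C^n$ vanishing at $0$, and let $\sD$ be the Weyl algebra. The \emph{Bernstein--Sato ideal} $B_F$ consists of the $b\in\C[s_1,\dots,s_p]$ with $bF^s\in\sD[s]F^{s+\one}$. Allowing denominators $Q(x)$ with $Q(0)\ne0$ gives the local ideal $B_{F,0}$. Take a log resolution $\pi\colon Y\to X$ and a simple normal crossings divisor $\sum E_i$ containing the exceptional locus and the zeros of $f_1\cdots f_p$. With $\nu_i$ the log discrepancies and $E_I^\circ$ the strata, the \emph{topological zeta function} is
\[
Z_F(s)=\sum_I\chi(E_I^\circ)\prod_{i\in I}\frac1{\nu_i+\sum_qs_q\ord_{E_i}f_q}.
\]
Using $E_I^\circ\cap\pi^{-1}(0)$ instead gives the local zeta function $Z_{F,0}$. The following is the sharp form of the conjecture of Igusa and Denef--Loeser \cite{DL}. Its set-theoretic version for $p>1$ is due to Budur \cite{Bud}.

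\begin{conj}\label{conj}
We have $B_F\cdot Z_F\subset\C[s]$ and $B_{F,0}\cdot Z_{F,0}\subset\C[s]$.
\end{conj}

For hyperplane arrangements, Davis and Yang \cite{DY} showed that the polar locus of $Z_F$ lies in the zero locus of $B_F$. Wu \cite{Wu} gave another proof for $p=1$. Both papers prove the $n/d$ conjecture of \cite{BMT}. Set-theoretic results are also known for monomial ideals \cite{HMY}, for Newton nondegenerate and log generic polynomials under non-resonance conditions \cite{Loe90,BV}, for tuples of plane curves \cite{Tan}, and for special poles of arbitrary polynomials \cite{BSZ,Est}. With multiplicities, much less is known; see \cite{Loe88} for reduced plane curves and \cite{Sai26} for certain cones. Our main result is the following.

\begin{thm}\label{thm:main}
Let $g_1,\dots,g_k$ be nonconstant products of homogeneous linear forms on $\C^n$, and let $\{1,\dots,k\}=G_1\sqcup\dots\sqcup G_p$ be a partition into nonempty sets. For all $c$ in a dense Zariski open subset of $\C^k$, Conjecture~\ref{conj} holds for the tuple
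\[
f_q=\sum_{j\in G_q}c_jg_j,\qquad q=1,\dots,p.
\]
\end{thm}

There is no hypothesis on the linear forms, their multiplicities, or the degrees of the $g_j$. If every $G_q$ is a singleton, the coefficients play no role, and we obtain Conjecture~\ref{conj} for every factorisation of a central arrangement. Non-central arrangements follow, since $Z_F$ is an integer combination of local zeta functions and units do not affect the local statement. If the linear forms are the coordinates, we obtain the conjecture for general polynomials with any prescribed supports.

The statement one would most like is Theorem~\ref{thm:main} for every $c$. Since monomials are products of linear forms, that is all of Conjecture~\ref{conj}, and we do not prove it. Nor do we treat $p$-adic zeta functions.

\subsection{Ideals and circuits}

Let $b_{\mathfrak a}$ be the Bernstein--Sato polynomial of an ideal $\mathfrak a$ \cite{BMS}, and $Z_{\mathfrak a}$ its global topological zeta function. The first consequence needs no genericity.

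\begin{cor}\label{cor:ideal}
If $\mathfrak a$ is generated by nonconstant products of linear forms, then $b_{\mathfrak a}Z_{\mathfrak a}$ is a polynomial.
\end{cor}

By a \emph{circuit} we mean a recursion
\begin{equation}\label{eq:circuit}
y_a=c_a\,\lambda_a(x,y_1,\dots,y_{a-1})\,\lambda_a'(x,y_1,\dots,y_{a-1})\quad(1\le a\le r),\qquad f=\lambda(x,y),
\end{equation}
where $\lambda_a,\lambda'_a,\lambda$ are nonzero linear forms. Every nonzero polynomial $f(x)$ vanishing at $0$ arises in this way with all $c_a=1$.

\begin{cor}\label{cor:circuit}
Fix arbitrary linear forms in \eqref{eq:circuit}. For general $c_1,\dots,c_r$, if $f\ne0$, then $b_fZ_f$ is a polynomial.
\end{cor}

\subsection{The method}

For an arrangement, every candidate pole of a suitable resolution is a root. This fails for sums: $x+y^d$ is smooth, but its Newton polygon gives the candidate $-1-1/d$. So we must match cancellations in $Z_F$ with the absence of roots.

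We pass to one exponent $z_j$ for each $g_j$. Since $c$ is general, a functional equation for $F^s$ yields a relation among the shifts $g^{z+u}$. On the other side, $Z_F$ is recovered from the zeta functions of the tuple $(g_j)$, twisted by characters. We decompose these into pieces attached to cells of subarrangements. Each piece is the leading term of an Archimedean integral, and the relation among the $g^{z+u}$ forces the required vanishing. The argument would break down when some $g_j$ has a simple factor shared with no other relevant term, as for the $B_1$-facets of \cite{Den}. In exactly that case the zeta function supplies a compensating factor $1+z_j$.

\subsection{Outline of the paper}

In \S\ref{sec:cells} we decompose the twisted zeta functions of an arrangement. In \S\ref{sec:arch} we construct the Archimedean integrals, and in \S\ref{sec:FE} we apply the functional equation to them. In \S\ref{sec:zeta} we compute $Z_F$ and $Z_{F,0}$. The results above are proved in \S\ref{sec:proof}.

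\subsection{Notation and conventions}

Write $g_j=\prod_{i\in\cA}\ell_i^{m_{ji}}$ with the $\ell_i$ pairwise non-proportional. Adding forms with exponent zero, we assume that the $\ell_i$ span $X^*$. For $J\subset\{1,\dots,k\}$, let $\cA_J$ be the set of $i$ such that $\ell_i$ divides some $g_j$ with $j\in J$. We write $\one_S$ for the indicator vector of a set $S$, and $v(S)=\sum_{i\in S}v_i$.

A \emph{flat} is a set $S\subset\cA$ containing every $i$ for which $\ell_i$ vanishes on $X_S=\bigcap_{i'\in S}\ker\ell_{i'}$. Its rank $\rk S$ is the codimension of $X_S$. Define $N\colon\R^{\cA}\to\R^k$ by $N(v)_j=\sum_im_{ji}v_i$, and put
\[
N_S=N(\one_S),\qquad a_S(z)=\rk S+\langle N_S,z\rangle .
\]
We regard $s_q$ as the function $z(G_q)$ of $z\in\C^k$.

\section{Cells and twisted zeta functions}\label{sec:cells}

In this section, we write the twisted zeta functions of $(g_1,\dots,g_k)$ so that a term which uses the hyperplanes of $g_j$ carries the factor $z_j$.

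\subsection{Cells}

Let $\Sigma$ be the fan in $\R_{\ge0}^{\cA}$ whose cones are spanned by $\one_{S_1},\dots,\one_{S_d}$, for chains of flats $\emptyset=S_0\subsetneq S_1\subsetneq\dots\subsetneq S_d$. We identify cones with chains. Let $\nu$ be the function which is linear on each cone and has $\nu(\one_S)=\rk S$. For $B\subset\cA$, let
\[
P_B=\{\gamma\in\R_{\ge0}^B\mid\gamma(S)\le\rk S\text{ for all flats }S\}\subset\R^{\cA}
\]
be the independence polytope.

\begin{defn}
Let $\gamma\in P_B$ with $\gamma_i>0$ for all $i\in B$. A flat $S$ is \emph{tight} if $\gamma(S)=\rk S$. The union $\sigma_\gamma$ of the cones of all chains of tight flats is called a \emph{$B$-cell}.
\end{defn}

We use the following standard facts on the faces of matroid polytopes \cite{Edm,FeS}.
\begin{enumerate}
\item[(C1)] A tight flat is spanned by its intersection with $B$. Projection to $\R^B$ identifies $\sigma_\gamma$ with the normal cone of $P_B$ at $\gamma$, unimodularly triangulated by $\Sigma$. In these coordinates $\nu$ is linear, and the faces of $\sigma_\gamma$ are $B$-cells.
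\item[(C2)] If $B\subset B'$, then a $B$-cell is a union of $B'$-cells. Indeed, $\sigma_\gamma$ is the union of the $B'$-cells in the normal cone of $P_{B'}$ at $\gamma$.
\item[(C3)] For a maximal chain $S_1\subset\dots\subset S_d$ in $\sigma_\gamma$, the forms in $B\cap(S_b\setminus S_{b-1})$ give an essential indecomposable arrangement, with repetitions, on $X_{S_{b-1}}/X_{S_b}$. Up to order, these \emph{blocks} do not depend on the chain. The smallest face of $P_B$ containing $\gamma$ is the product of their base polytopes and the independence polytope of $B\setminus S_d$ on $X_{S_d}$. Conversely, a chain of flats spanned by subsets of $B$, with indecomposable blocks, is a maximal chain of a unique $B$-cell.
\end{enumerate}
For a cone or cell $\sigma$, with its lattice measure $dv$, set
\[
\Vol_\sigma(z)=\int_\sigma e^{-\nu(v)-\langle N(v),z\rangle}dv=\sum_{\substack{\tau\subset\sigma\\ \dim\tau=\dim\sigma}}\ \prod_{S\in\tau}\frac1{a_S(z)},\qquad
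R_{J,\sigma}=\frac{\Vol_\sigma}{\prod_{j\notin J}(-z_j)}.
\]

\subsection{The decomposition}

For flats $S\subsetneq T$, let $e(S,T)$ be the Euler characteristic of the complement in $\PP(X_S/X_T)$ of the hyperplanes in $T\setminus S$. For a chain $\tau$, put $e(\tau)=\prod_be(S_{b-1},S_b)$ if $S_d=\cA$, and $e(\tau)=0$ otherwise.

Let $\theta$ be a homomorphism from $\Z^k$ to an abelian group, and put $J_\theta=\{j\mid\theta(\one_j)\ne0\}$. A flat $S$ is \emph{$\theta$-trivial} if $\theta(N_S)=0$. A cone or cell is $\theta$-trivial if all its flats are. Define
\[
Z^\theta(z)=\sum_{\tau\ \theta\text{-trivial}}e(\tau)\Vol_\tau(z).
\]
Call $(J,\sigma)$ \emph{$\theta$-admissible} if $J\supset J_\theta$ and $\sigma$ is a $\theta$-trivial $\cA_J$-cell.

\begin{prop}\label{prop:decomp}
The function $Z^\theta/\prod_{j\notin J_\theta}(-z_j)$ is a $\C[z]$-linear combination of the $R_{J,\sigma}$ with $(J,\sigma)$ $\theta$-admissible.
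\end{prop}

For $\theta=0$, the functions $Y_T$ in the proof are multivariate forms of the M\"obius inversion studied in \cite{MMS,FV}.

\begin{proof}
Put $A=\cA_{J_\theta}$ and $\lambda_i=\sum_jm_{ji}z_j$, so that $a_S=\rk S+\lambda(S)$. For flats $S\subsetneq T$, define $e'(S,T)$ as follows.
\begin{itemize}
\item If $S\cup(A\cap T)$ spans $T$, it is the Euler characteristic of the complement in $\PP(X_S/X_T)$ of the hyperplanes in $(A\cap T)\setminus S$.
\item If $A\cap T\subset S$ and $\rk T=\rk S+1$, it is $-\lambda(T\setminus S)$.
\item Otherwise it is zero.
\end{itemize}
Let $Z_T$ be the sum of $\prod_be(S_{b-1},S_b)/a_{S_b}$ over the $\theta$-trivial chains ending at $T$. Define $Y_T$ likewise using $e'$, with $Z_\emptyset=Y_\emptyset=1$. We claim that
\begin{equation}\label{eq:ZY}
Z_T=\sum_{S\in\mathcal I}Y_S,\qquad\mathcal I=\{S\mid A\cap T\subset S\subset T\}.
\end{equation}
All $S\in\mathcal I$ have $\theta(N_S)=\theta(N_T)$, so both sides vanish unless $T$ is $\theta$-trivial. Suppose that it is, and use induction on $T$. For a flat $S\subset T$ outside $\mathcal I$, let $\bar S$ be the flat spanned by $S\cup(A\cap T)$.

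Substitute \eqref{eq:ZY} into $a_TZ_T=\sum_{S'\subsetneq T}e(S',T)Z_{S'}$. By additivity, the coefficient of $Y_S$ is the Euler characteristic of $\PP(X_S/X_T)$ minus the hyperplanes in $(A\cap T)\setminus S$. For $S\in\mathcal I$ this is a projective space. Otherwise it is an affine bundle over the corresponding complement in $\PP(X_S/X_{\bar S})$. Hence
\[
a_TZ_T=\sum_{S\in\mathcal I}(\rk T-\rk S)Y_S+\sum_{S\notin\mathcal I}e'(S,\bar S)Y_S.
\]
The flats of rank $\rk S+1$ between $S$ and $T$ partition $T\setminus S$. So summing $a_{S'}Y_{S'}=\sum_{S\subsetneq S'}e'(S,S')Y_S$ over $S'\in\mathcal I$ gives
\[
\sum_{S\in\mathcal I}a_SY_S=-\sum_{S\in\mathcal I}\lambda(T\setminus S)Y_S+\sum_{S\notin\mathcal I}e'(S,\bar S)Y_S.
\]
Subtracting and using $a_T=a_S+\rk T-\rk S+\lambda(T\setminus S)$ proves \eqref{eq:ZY}.

Now take $T=\cA$, and expand each factor $\lambda(S_b\setminus S_{b-1})$ as a sum. This writes $Z^\theta$ as a sum over $I\subset\cA\setminus A$ of $\pm\prod_{i\in I}\lambda_i$ times a combination of the $\Vol_\tau$. Put $B=A\cup I$. The chains $\tau$ that occur are the $\theta$-trivial chains of flats spanned by subsets of $B$, with $S_d\supset B$, in which each block is a subset of $A$ or a single element of $I$. The coefficient of $\tau$ is the product of the Euler characteristics of the projectivised complements of its blocks, and so vanishes unless all blocks are indecomposable. The conditions and the coefficient depend only on the blocks. By (C3), we therefore have a combination of the $\Vol_\sigma$ for $\theta$-trivial $B$-cells $\sigma$.

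Finally, each monomial in $z$ of $\prod_{i\in I}\lambda_i$ is divisible by $\prod_{j\in J\setminus J_\theta}z_j$ for some $J\supset J_\theta$ with $B\subset\cA_J$. We conclude by (C2).
\end{proof}

\section{Archimedean integrals attached to cells}\label{sec:arch}

In this section, we realise $\Vol_\sigma$ as the leading term of an integral with few poles. Recall that on $\C$ the distributions $y^{a-1}\bar y^{a'-1}$, for fixed $a-a'\in\Z$, form a meromorphic family. Its poles are simple and occur where $a$ and $a'$ both lie in $\Z_{\le0}$. The residue at $a=a'=0$ is $\pi\delta_0$.

\subsection{A non-vanishing lemma}

We need two results on a smooth projective variety $Y$ with a simple normal crossings divisor $E$.
\begin{enumerate}
\item[(V)] If $Y\setminus E$ is affine and a line bundle $\mathcal L$ is $\Q$-linearly equivalent to $\sum\delta_iE_i$ with all $0<\delta_i<1$, then $H^b(\Omega^a_Y(\log E)\otimes\mathcal L^{-1})=0$ for $a+b\ne\dim Y$ \cite[\S6]{EV}.
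\item[(D)] Let $\cK,\cK'$ be the logarithmic de Rham complexes of two lattices in a unitary rank one local system on $Y\setminus E$. Suppose that along each $E_i$ exactly one of the two residues is positive. Then $\int\xi\wedge\bar\eta$, regularised by analytic continuation in the exponents, is a perfect pairing between their hypercohomology groups of degree $\dim Y$. This is Verdier duality; see \cite[Lemma 3.2]{BSZ}.
\end{enumerate}
The next proof follows the pattern of \cite{Wu,BSZ}, with a non-integral point of the base polytope chosen as in \cite[\S6.1]{DY}. The use of antiholomorphic twists to detect roots goes back to Barlet \cite{Bar}.

\begin{lem}\label{lem:nonvan}
Let $(\ell_i)_{i\in B}$ be an essential indecomposable arrangement on $\C^r$, with repetitions allowed and with base polytope $P$. Let $\alpha\in\R^B$ with $\alpha(B)=r$, and let $\Omega$ be the contraction of the volume form with the Euler field. For all sufficiently large and divisible $M$, there is $\gamma$ in the relative interior of $P$ such that $\mu=M(\alpha-\gamma)$ is integral and
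\[
\int_{\PP^{r-1}}|\ell|^{-2\alpha'}\bar\ell^{\mu}\,\Omega\wedge\bar\Omega\qquad(\alpha'(B)=r),
\]
continued from a neighbourhood of $\alpha'=\gamma+\mu/2$, is holomorphic and nonzero at $\alpha'=\alpha$.
\end{lem}

\begin{proof}
By indecomposability, $P$ spans the hyperplane $\gamma(B)=r$. If $r=1$, any interior $\gamma$ with $\alpha-\gamma$ rational will do. Let $r\ge2$, and let $Y$ be the closure of the projectivised complement in the permutohedral toric variety. This is the wonderful model, with boundary divisors $E_S$ indexed by the proper nonempty flats.

Put $r_S=\rk S-\alpha(S)$, and let $y_S$ be a local equation of $E_S$. The multivalued forms $\prod y_S^{r_S}\cdot\Omega_Y^\bullet(\log E)$ form a logarithmic de Rham complex $\cK$ with residues $r_S$. Its top term is generated by $\omega=\ell^{-\alpha}\Omega$, so $\cK^a\cong\Omega^a_Y(\log E)\otimes\omega_Y(E)^{-1}$.

Choose a rational $\gamma^0\in P$ with all $\gamma^0(S)\notin\Z$, and put $D=\sum\lfloor\rk S-\gamma^0(S)\rfloor E_S\ge0$. The form $\ell^{-\gamma^0}\Omega$ shows that (V) applies to $\omega_Y(E-D)$. Thus the Hodge--de Rham spectral sequence of $\cK(D)$ is concentrated in total degree $r-1$. The class of $\omega$ is therefore nonzero in $\mathbb H^{r-1}(\cK(D))$, hence also in $\mathbb H^{r-1}(\cK)$.

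The minimum of $\mu(S)$ on the polytope $\alpha-P$ is $-r_S$. Shrinking this polytope and adding a small permutohedron, we get a nearby rational polytope $P'$ in its relative interior whose normal fan is the permutohedral fan. Then $\rho_S=\min_{\mu\in P'}\mu(S)$ is positive if $r_S\le0$ and negative if $r_S>0$. For large divisible $M$, the complex $\cK'=\cK(-\sum M\rho_SE_S)$ has residues $r_S+M\rho_S$, so (D) applies.

This twist is the restriction of the ample toric line bundle of $MP'$. By Serre vanishing, $\mathbb H^{r-1}(\cK')$ is spanned by the forms $\ell^\mu\omega$ with $\mu\in MP'$ integral. One of them pairs nontrivially with $\omega$, and this pairing is the stated integral.
\end{proof}

\subsection{The leading term}

\begin{prop}\label{prop:arch}
Let $\sigma$ be an $\cA_J$-cell, and let $\beta\in\R^J\subset\R^k$ satisfy $\nu(v)=\langle N(v),\beta\rangle$ on $\sigma$. Put $\alpha_i=\sum_j\beta_jm_{ji}$. There are $M>1$ and $\gamma$ with $\sigma=\sigma_\gamma$ and $\mu=M(\alpha-\gamma)\in\Z^{\cA_J}$ such that the following holds. Call a nonempty flat \emph{polar} if $\rk S-\alpha(S)+\mu(S)\in\Z_{\le0}$. For $u\in\Z^k$ and $\phi\in C_c^\infty(X)$, let $I_u(z;\phi)$ be the meromorphic continuation of $\int_Xg^u|g|^{2z}\bar\ell^\mu\phi$.
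\begin{enumerate}
\item Nonempty tight flats are polar. A polar flat has $\alpha(S)\le\gamma(S)$, with equality only if it is tight.
\item Near $-\beta$, the function $I_u$ is a finite sum of holomorphic functions divided by products of the forms $\langle N_S,z+\beta\rangle$, with $S$ polar and $\langle N_S,u\rangle\le0$.
\item For some $\phi$ we have $I_0=\sum_{\tau\subset\sigma}h_\tau\Vol_\tau$ near $-\beta$, where the $h_\tau$ are holomorphic and $h_\tau(-\beta)$ is the same nonzero number for all $\tau$ of maximal dimension.
\end{enumerate}
\end{prop}

\begin{proof}
By hypothesis, $\alpha$ lies in the affine span $H$ of the face of $P_{\cA_J}$ dual to $\sigma$. This face is the product described in (C3). On each block, choose $\gamma$ by Lemma~\ref{lem:nonvan}, with a common $M$. On the last factor, choose an interior point with $M(\alpha-\gamma)$ integral. Tight flats have $\alpha(S)=\gamma(S)=\rk S$, so (1) follows from
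\[
\rk S-\alpha(S)+\mu(S)=\bigl(\rk S-\gamma(S)\bigr)+(M-1)\bigl(\alpha(S)-\gamma(S)\bigr).
\]

Pull back to the wonderful model of $X$ obtained by blowing up all the $X_S$. Its closed strata $E_\tau$ are indexed by chains. Along $E_S$ the integrand has exponents $a=a_S(z+u)$ and $a'=a_S(z)+\mu(S)$. A pole through $-\beta$ thus requires that $S$ be polar and that $\langle N_S,u\rangle\le\alpha(S)-\rk S$. By (1), the right side is at most $0$, with equality only for tight $S$. This proves (2) and the form of the expansion in (3).

For maximal $\tau=(S_1\subset\dots\subset S_d)$, the number $h_\tau(-\beta)$ is $\pi^d$ times the regularised integral over $E_\tau$ of the residue of $|\ell|^{-2\alpha}\bar\ell^\mu\phi$. Replace $\alpha$ by a variable $\alpha'$ in the complexification of $H$. The integral is meromorphic in $\alpha'$, and it is holomorphic at $\alpha$ because no further tight flat can be added to $\tau$. It converges absolutely near $\gamma+\mu/2$, where $(a+a')/2=\rk S-\gamma(S)>0$ on each boundary divisor of $E_\tau$. There we may compute it on the birational model $\prod_b\PP(X_{S_{b-1}}/X_{S_b})\times X_{S_d}$.

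Use coordinates on $X$ that include a basis of each block. Up to a constant independent of $\tau$, we obtain the product of the integrals of Lemma~\ref{lem:nonvan} and of
\[
\int_{X_{S_d}}\phi\prod_{i\in\cA_J\setminus S_d}|\ell_i|^{-2\alpha'_i}\bar\ell_i^{\mu_i}.
\]
By (C3), this product does not depend on $\tau$. The last factor is nonzero at $\alpha$ if $\phi$ is a narrow bump function at a general point of $X_{S_d}$.
\end{proof}

\section{The functional equation}\label{sec:FE}

In this section, we turn a Bernstein--Sato equation for $F$ into a vanishing statement for the $R_{J,\sigma}$. We treat the \emph{global case} $(B_F,Z_F)$ and the \emph{local case} $(B_{F,0},Z_{F,0})$ together. Let $b$ be the greatest common divisor of the ideal in question, at a general $c$. By Sabbah and Gyoja \cite{Sab,Gyo}, it is a product of affine forms over $\Q$. Put $\tilde b=b/(s_1+1)$ if $s_1+1$ divides $b$, and $\tilde b=b$ otherwise. Write $s'=(s_2,\dots,s_p)$.

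\subsection{One exponent for each term}

Both ideals are determined by
\[
\mathfrak I=(\operatorname{Ann}F^s+\sD[s]f_1\cdots f_p)\cap\C[x,s],
\]
which is found by a Gr\"obner basis computation \cite{OT}. Such a computation over $\C(c)$ specialises to all $c$ in a dense open set. So the greatest common divisor of $B_F$ is constant for general $c$, and $b$ is one of its finitely many divisors. The intersections of $(\mathfrak I:b)$ with $\C[x,s']$ and with $\C[s']$ therefore also commute with general specialisation.

After division by $b$, our ideal vanishes in codimension at least two, so it contains a nonzero polynomial in $s'$. Hence, with the $c_j$ as indeterminates,
\begin{equation}\label{eq:BS}
Q\,(s_1+1)\,\tilde b\,F^s=P\,f_1F^s,\qquad P\in\sD[s,c],\quad Q\in\C[x,s',c],\quad Q|_{x=0}\ne0.
\end{equation}
In the global case $Q$ does not involve $x$.

Let $\mathbf d=(\deg g_j)_j$. Fix $w^0\in\R^k$ with $1,w^0_1,\dots,w^0_k$ linearly independent over $\Q$. For a large integer $\kappa$, put
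\begin{equation}\label{eq:w}
w=w^0+\kappa\mathbf d\ \text{ (global case)},\qquad w=w^0-\kappa\mathbf d\ \text{ (local case)}.
\end{equation}
For $u\in\Z^k$, let $\Gamma_u(z)=\prod_j\Gamma(z_j+1)/\Gamma(z_j+u_j+1)$, a rational function. The next proof uses a formal $\Gamma$-series as in \cite{GKZ}; compare \cite{BMS,Mus}.

\begin{lem}\label{lem:mellin}
There are $0\ne Q_0\in\C[s']$, a finite set $\mathcal U\subset\Z^k$ and $P_u\in\sD[z]$ such that
\begin{equation}\label{eq:mellin}
Q_0\,\tilde b\,g^z=\sum_{u\in\mathcal U}\Gamma_u(z)\,P_u\,g^{z+u}.
\end{equation}
Each $u\in\mathcal U$ has $u(G_q)=0$ for $q\ge2$, and $\langle t\one_{G_1}+w,u\rangle>0$ for $t\gg0$.
\end{lem}

\begin{proof}
For $m\in\Z^p$, define a formal series in $c^{\pm1}$ by
\[
\Theta(F^{s+m})=\prod_q\frac{\Gamma(s_q+m_q+1)}{\Gamma(s_q+1)}\sum_{u:\ u(G_q)=m_q\ \forall q}\Gamma_u\,c^ug^{z+u}.
\]
We have $\Gamma_{u-\one_j}=(z_j+u_j)\Gamma_u$. This gives $f_q\Theta(F^{s+m})=\Theta(F^{s+m+\one_q})$, and
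\[
\partial\,\Theta(F^{s+m})=\sum_q(s_q+m_q)(\partial f_q)\,\Theta(F^{s+m-\one_q})
\]
for each derivation $\partial$ in $x$. So $\Theta$ extends to a $\sD[s,c]$-linear map on $\C[x,s,c,1/f_1\cdots f_p]F^s$.

Give $x$ degree $1$ and $c_j$ degree $-\deg g_j$. Taking a homogeneous component of \eqref{eq:BS}, we may assume that $Q=\sum Q^{(u)}c^u$ is homogeneous. Let $u_0$ be the unique exponent of $Q$ maximising $\langle w,u\rangle$, and put $Q_0=Q^{(u_0)}$. In the local case $u_0$ minimises $\langle\mathbf d,u\rangle$, and hence $\deg_xQ^{(u)}$. So $Q_0$ is independent of $x$ in both cases.

Apply $\Theta$ to \eqref{eq:BS}, cancel $s_1+1$, and take the coefficient of $c^{u_0}$. The terms on the right have $u(G_1)=1$. The terms on the left other than $Q_0\tilde bg^z$ have $u(G_1)=0$ and $\langle w,u\rangle>0$.
\end{proof}

\subsection{Vanishing of inverse Laplace transforms}\label{subsec:neg}

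Fix small negative numbers $s_2,\dots,s_p$ with $Q_0(s')\ne0$ and with $1,s_2,\dots,s_p$ linearly independent over $\Q$. Let $L$ be the affine space $\{z\mid z(G_q)=s_q\text{ for }q\ge2\}$. The linear parts of real affine functions on $L$ form the space
\[
V=\R^k/\langle\one_{G_2},\dots,\one_{G_p}\rangle.
\]
Choose a real origin $z^0\in L$ with $z^0_j=0$ for $j\in G_1$.

Let $R=h/\prod A_i$, where $h$ is a polynomial and the $A_i$ are real affine functions on $L$ that are all positive at some point. The formula $1/A=\int_0^\infty e^{-tA}dt$ writes
\[
R(z)=\int_Ve^{-\langle\xi,z-z^0\rangle}\check R(\xi)
\]
for a distribution $\check R$ supported on the cone spanned by the linear parts of the $A_i$. By uniqueness of Laplace transforms, $R\mapsto\check R$ respects any linear relation in which all denominators are positive at a common point. This applies to the $a_S$ and $-z_j$, which are positive where all $z_j$ are small and negative.

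Call $R$ \emph{negligible} if $\check R$ vanishes on the open cone
\[
\mathcal C=\{\xi\in V\mid\langle\xi,u\rangle>0\text{ for all }u\in\mathcal U\}.
\]
Polynomial multiples of negligible functions are negligible.

\begin{prop}\label{prop:neg}
Put $h_\theta=\tilde b\prod_{j\notin J_\theta}(1+z_j)$. If $(J,\sigma)$ is $\theta$-admissible, then $h_\theta R_{J,\sigma}$ is negligible.
\end{prop}

\begin{proof}
\emph{Step 1: reduction to Proposition~\ref{prop:arch}.} We use induction on $\dim\sigma-|J|$. View $\sigma$ as a convex cone by (C1). The functions $\nu$ and $N(\cdot)_j$ for $j\in J$ are linear on it. For $j\notin J$, the function $N(\cdot)_j$ is continuous, and linear on each $\cA_{J\cup\{j\}}$-cell in $\sigma$. For $v$ in the span of $\sigma$, put $A_v=\nu(v)+\sum_{j\in J}z_jN(v)_j$.

Differentiate the integrand of $\Vol_\sigma$ along $v$ and apply the divergence theorem. This shows that $A_vR_{J,\sigma}$ is a constant linear combination of functions $R_{J,\sigma'}$ with $\sigma'$ a facet of $\sigma$, and $R_{J\cup\{j\},\sigma'}$ with $j\notin J$ and $\sigma'\subset\sigma$. By (C2), so is $z_jR_{J,\sigma}$ for $j\notin J$. All these pairs are admissible and covered by induction. If the $A_v$ and the $z_j$ for $j\notin J$ have no common zero on $L$, a linear combination of them equals $1$ on $L$, and we are done.

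Otherwise they have a real common zero $-\beta\in L$, and Proposition~\ref{prop:arch} applies. Keep its notation and put
\[
K=\{j\notin J\}\cup\{j\mid\beta_j\in\Z_{\ge2}\}\cup\{j\in J_\theta\mid\beta_j=1\}.
\]

\emph{Step 2: for polar $S$, the vector $N_S$ is not supported on $K$.} Suppose that it is. Each $i\in S\cap\cA_J$ then has $\alpha_i\ge1\ge\gamma_i$. By Proposition~\ref{prop:arch}(1), the flat $S$ is tight and $\alpha_i=\gamma_i=1$ for all such $i$. Since $S$ is tight, there is at least one such $i$. Now $\alpha_i=1$ means that exactly one $j\in J$ has $m_{ji}>0$, and that $m_{ji}=\beta_j=1$. As $j\in K$, we have $j\in J_\theta$, so $\theta(N_{\{i\}})=\theta(\one_j)\ne0$. But $\gamma_i=1$ means that the flat $\{i\}$ is tight. This contradicts the $\theta$-triviality of $\sigma$.

\emph{Step 3: the $N_S$ for polar $S$ and the $-\one_j$ for $j\in K$ lie in an open half-space of $V$.} If not, there is a rational relation
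\[
\sum_Sv_SN_S-\sum_{j\in K}\lambda_j\one_j=\sum_{q\ge2}t_q\one_{G_q}
\]
with $v_S,\lambda_j\ge0$ not all zero. Pair it with $\beta$. The left side is rational, since $\alpha(S)$ and $\beta_j$ are integers. The right side is $-\sum t_qs_q$. So all $t_q$ vanish. Step~2 then gives $v_S=0$ for all $S$, and hence $\lambda_j=0$ for all $j$, a contradiction.

\emph{Step 4: integration.} Multiply \eqref{eq:mellin} by $\bar g^z\bar\ell^\mu\phi$, with $\phi$ as in Proposition~\ref{prop:arch}(3). Integrate by parts for $\operatorname{Re}z\gg0$, noting that $P_u$ commutes with the antiholomorphic factor. After analytic continuation, we get
\begin{equation}\label{eq:int}
\frac{Q_0\,h_\theta\,I_0(z;\phi)}{\prod_{j\notin J}(-z_j)}=\sum_{u\in\mathcal U}\frac{\Gamma_u\prod_{j\notin J_\theta}(1+z_j)}{\prod_{j\notin J}(-z_j)}\,I_u(z;P_u^*\phi).
\end{equation}
The $j$th factor of $\Gamma_u$ is a polynomial divisible by $z_j$ if $u_j<0$, and is $1/((z_j+1)\cdots(z_j+u_j))$ otherwise. So the only polar factors of the fraction at $-\beta$ are the forms $-(z_j+\beta_j)$ with $j\in K$ and $u_j\ge\beta_j\ge0$. Together with Proposition~\ref{prop:arch}(2), this shows that each polar factor of the $u$th term is $\langle\xi,z+\beta\rangle$, where $\xi$ is one of the vectors in Step~3 and $\langle\xi,u\rangle\le0$.

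By Step~3, we may restrict \eqref{eq:int} to $L$, and all the polar factors, including those of $R_{J,\sigma}$, are positive at a common point of $L$. Expand into homogeneous components in $z+\beta$. Each component of the $u$th term has inverse Laplace transform supported in $\{\langle\xi,u\rangle\le0\}$, and so is negligible.

Let $h^0$ be the lowest component of $h_\theta|_L$. By Proposition~\ref{prop:arch}(3), the component of the left side of degree $\deg h^0-\dim\sigma-(k-|J|)$ is a nonzero multiple of $h^0R_{J,\sigma}$. So this function is negligible. Since $h_\theta$ is a product of affine functions, $h^0$ divides $h_\theta|_L$, and the proposition follows.
\end{proof}

\section{The zeta function of a general tuple}\label{sec:zeta}

In this section, we express the zeta function as a limit of integrals over polyhedra. Let $Z$ denote $Z_F$ or $Z_{F,0}$, with $w$ as in \eqref{eq:w}. From now on, $J$ ranges over the sets meeting every $G_q$. For $\epsilon\ge0$ and a rational cone $\tau\subset\R^{\cA}$, put
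\begin{gather*}
t_q(v)=\min_{j\in G_q}\bigl(N(v)_j-\epsilon w_j\bigr),\\
C_\epsilon(J,\tau)=\{v\in\tau\mid N(v)_j-\epsilon w_j=t_q(v)\text{ for all $q$ and all }j\in J\cap G_q\}.
\end{gather*}
Let $\ind(J,\tau)$ be the index of the image of the lattice of $\tau$ in $\Z^J/\langle\one_{J\cap G_1},\dots,\one_{J\cap G_p}\rangle$. The vector $w$ lies in no rational hyperplane. So for $\epsilon>0$, if $C_\epsilon(J,\tau)$ is nonempty, it has dimension $\dim\tau-|J|+p$ and the index is finite. We give it the lattice measure, and omit empty polyhedra from sums. Finally, put
\[
\eta_J=\prod_{q:\ |J\cap G_q|\ge2}(-1)^{|J\cap G_q|-1}\frac{s_q}{s_q+1}.
\]

\begin{prop}\label{prop:zeta}
For general $c$, large $\kappa$, and $s$ near $0$,
\[
Z(s)=\lim_{\epsilon\to0^+}\sum_J\sum_{\tau\in\Sigma}\eta_J\,e(\tau)\ind(J,\tau)\int_{C_\epsilon(J,\tau)}e^{-\nu-\sum_qs_qt_q}.
\]
\end{prop}

\begin{proof}
The complement $U\subset(\C^*)^{\cA}$ of the arrangement has tropicalisation $|\Sigma|+\R\one$. Choose a complete unimodular fan $\Delta$ compatible with the positive orthant, with the cones $\tau+\R\one$ for $\tau\in\Sigma$, and with the domains of linearity of the functions $\min_{j\in G_q}N(v)_j$. The closure $\bar U$ of $U$ in the toric variety of $\Delta$ is smooth and transverse to the orbits \cite{Tev}. Write $U_\rho$ for its strata.

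Over the interior of $\tau+\R\one$, the initial degeneration of $U$ is the product of the complements of the successive minors. If $\rho$ is full-dimensional in such a cone, with $\tau$ a chain ending at $\cA$, then $\chi(U_\rho)=e(\tau)$. Otherwise a torus acts freely on $U_\rho$, and $\chi(U_\rho)=0$.

The strata with $\rho$ in the orthant form a smooth variety, proper and birational over $X$, whose boundary divisors have log discrepancies given by $\nu$. The strata over $0$ are those for which $\rho$ meets the open orthant. The $g_j$ with $j\in G_q$ define a toric morphism to a projective space. Let $H_q$ be the pullback of the hyperplane class. The strict transform of $\{f_q=0\}$ is the pullback of a general hyperplane, so by Bertini we have a log resolution. The logarithmic Gauss--Bonnet formula gives
\begin{equation}\label{eq:GB}
Z(s)=\sum_\rho\Bigl(\int_\rho e^{-\nu-\sum_qs_qt_q}\Bigr)\Big|_{\epsilon=0}\ \int_{\bar U_\rho}c\bigl(T_{\bar U}(-\log)\bigr)\prod_q\Bigl(1-\frac{s_q}{s_q+1}\cdot\frac{H_q}{1+H_q}\Bigr).
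\end{equation}
Here $\rho$ lies in the orthant in the global case, and meets the open orthant in the local case.

Apply the fan displacement rule for toric morphisms \cite{FS}, with displacement $w$, and intersect with $\bar U$. It says that
\[
\prod_qH_q^{n_q}\cap[\bar U_\rho]=\sum\ind(J,\rho')\,[\bar U_{\rho'}],
\]
summed over the pairs with $|J\cap G_q|=n_q+1$, $\dim\rho'=\dim\rho+\sum n_q$, $\rho\subset C_0(J,\rho')$ and $C_1(J,\rho')\ne\emptyset$. Now $C_0(J,\rho')$ is a face of $\rho'$ and is the recession cone of $C_1(J,\rho')$. So the conditions say that $C_1(J,\rho')$ has recession cone $\rho$ and the same dimension as $\rho$.

As $\epsilon\to0$, the integral over $C_\epsilon=\epsilon C_1$ tends to the integral over the recession cone if that cone has full dimension in this sense, and to zero otherwise. Hence \eqref{eq:GB} is the limit of
\begin{equation}\label{eq:refined}
\sum\eta_J\,\chi(U_{\rho'})\ind(J,\rho')\int_{C_\epsilon(J,\rho')}e^{-\nu-\sum_qs_qt_q},
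\end{equation}
summed over the pairs whose recession cone $\rho$ has full dimension and occurs in \eqref{eq:GB}.

It remains to replace the last condition by the condition that $\rho'$ lie in the orthant. We may assume $\chi(U_{\rho'})\ne0$. The two conditions can differ only when $\rho$ lies in the boundary of the orthant. Then $\min_iv_i$, which is linear on $\rho'$, vanishes on $\rho$ and so is constant on $C_1(J,\rho')$. Since $N(\one)=\mathbf d$, adding $\pm\kappa\mathbf d$ to $w^0$ translates the affine span of $C_1(J,\rho')$ by $\pm\kappa\one$. For large $\kappa$, the constant is therefore positive in the global case and negative in the local case. So $\rho'$ lies in the orthant exactly when $\rho$ occurs in \eqref{eq:GB}. Collecting in \eqref{eq:refined} the cones $\rho'$ that subdivide each $\tau\in\Sigma$ gives the result.
\end{proof}

\section{The Strong Monodromy Conjecture}\label{sec:proof}

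In this section, we prove the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $s'$ as in \S\ref{subsec:neg}. Let $\varrho_{J,\tau,\epsilon}$ be the image under $t_1$ of the measure $\ind(J,\tau)e^{-\nu-\sum_{q\ge2}s_qt_q}$ on $C_\epsilon(J,\tau)$. As in the last proof, these measures converge as $\epsilon\to0$ to measures on $[0,\infty)$. Each $\Pi_J=(s_1+1)\tilde b\,\eta_J$ is a polynomial in $s_1$. Put
\[
D_\epsilon=\sum_{J,\tau}e(\tau)\,\Pi_J(\partial_t)\,\varrho_{J,\tau,\epsilon},\qquad D_0=\lim_{\epsilon\to0^+}D_\epsilon.
\]
By Proposition~\ref{prop:zeta}, the Laplace transform of $D_0$ is $(s_1+1)\tilde bZ$. We show that $D_0$ is supported at $0$.

There is $T$ such that, for $t>T\epsilon>0$, the point $\xi_t=t\one_{G_1}+\epsilon w$ lies in $\mathcal C$ and in no proper subspace of $V$ spanned by vectors $N_S$ and $\one_j$. All the $\check R_{J,\tau}$ are smooth there. By construction, $\check R_{J,\tau}$ is the image of the measure $e^{-\nu(v)-\langle N(v)-\lambda,z^0\rangle}dv\,d\lambda$ on $\tau\times\R_{\ge0}^{J^c}$ under $(v,\lambda)\mapsto N(v)-\lambda$. The preimage of the line $\{\xi_t\}$ is identified with $C_\epsilon(J,\tau)$, and the induced map of lattices to $\Z^k/\langle\one_{G_1},\dots,\one_{G_p}\rangle$ has cokernel of order $\ind(J,\tau)$. So for $t>T\epsilon$, the density of $\varrho_{J,\tau,\epsilon}$ is
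\[
e^{\epsilon\langle w,z^0\rangle}\ind(J,\tau)^2\,\check R_{J,\tau}(\xi_t).
\]
If the index is infinite, $\check R_{J,\tau}$ vanishes near $\xi_t$.

Let $m$ be divisible by all the finite indices, and let $\theta$ range over the homomorphisms $\Z^k\to(\Z/m)^2$ that kill every $\one_{G_q}$. When finite, $\ind(J,\tau)^2$ is the number of $\theta$ such that $J_\theta\subset J$ and $\tau$ is $\theta$-trivial. Differentiation along $\one_{G_1}$ corresponds to multiplication by $s_1$. Thus $D_\epsilon(t)=e^{\epsilon\langle w,z^0\rangle}\check R(\xi_t)$ for $t>T\epsilon$, where
\[
R=(s_1+1)\,\tilde b\,\sum_\theta\frac{Z^\theta}{\prod_{j\notin J_\theta}(-z_j)}\ \sum_{J\supset J_\theta}\eta_J\prod_{j\in J\setminus J_\theta}(-z_j).
\]
The inner sum is a product over $q$. If $J_\theta\cap G_q=\emptyset$, the $q$th factor is
\[
-s_q-\frac{s_q}{s_q+1}\Bigl(\prod_{j\in G_q}(1+z_j)-1-s_q\Bigr)=-\frac{s_q}{s_q+1}\prod_{j\in G_q}(1+z_j).
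\]
Otherwise $|J_\theta\cap G_q|\ge2$, because $\theta(\one_{G_q})=0$, and the factor is $\pm\frac{s_q}{s_q+1}\prod_{j\in G_q\setminus J_\theta}(1+z_j)$. Hence
\[
R=s_1\prod_{q\ge2}\frac{s_q}{s_q+1}\ \sum_\theta\pm\frac{h_\theta\,Z^\theta}{\prod_{j\notin J_\theta}(-z_j)}.
\]
This is negligible by Propositions~\ref{prop:decomp} and~\ref{prop:neg}. So $D_\epsilon$ vanishes for $t>T\epsilon$, the distribution $D_0$ is supported at $0$, and $(s_1+1)\tilde bZ$ is a polynomial in $s_1$. The permitted $s'$ are Zariski dense, so the denominator of the rational function $(s_1+1)\tilde bZ$ does not involve $s_1$.

If $s_1+1$ divides $b$, this function is $bZ$. If not, we claim that $Z$ has no pole along $s_1=-1$. Such a pole would require a divisor on the resolution, meeting $\pi^{-1}(0)$ in the local case, along which $f_1$ vanishes and $f_2,\dots,f_p$ do not. There would then be points, arbitrarily near $0$ in the local case, at which $f_1$ is a power of a coordinate and the other $f_q$ are units. The Bernstein--Sato equation at such a point forces $s_1+1$ to divide $b$. This proves the claim.

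In either case the denominator of $bZ$ does not involve $s_1$. The same holds for each $s_q$ by symmetry, so $bZ$ is a polynomial.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ideal}]
Let $\mathfrak a=(g_1,\dots,g_k)$, and put $f=\sum y_jg_j$ with new variables $y_j$. Rescaling the $y_j$ makes the coefficients general, so $b_fZ_f$ is a polynomial. By \cite[Theorem 1.1]{Mus}, we have $b_f=(s+1)b_{\mathfrak a}$.

Compute $Z_f$ on the product of $\C^k$ with a log resolution of $\mathfrak a$. The strict transform of $f$ meets each fibre $\C^k$ in a hyperplane. This hyperplane has Euler characteristic $1$ and its complement has Euler characteristic $0$. So $Z_f=Z_{\mathfrak a}/(s+1)$, and $b_{\mathfrak a}Z_{\mathfrak a}=b_fZ_f$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:circuit}]
Treat the $y_a$ as independent variables, add variables $v_a$, and put
\[
W=\lambda(x,y)+\sum_av_ay_a',\qquad y'_a=y_a-c_a\lambda_a\lambda_a'.
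\]
Up to rescaling $W$ and the $v_a$, this is a general combination of $\lambda$, the $v_ay_a$ and the $v_a\lambda_a\lambda_a'$. So $b_WZ_W$ is a polynomial. In the coordinates $(x,y')$ we have $\lambda=f(x)+\sum_ay'_ah_a(x,y')$. After replacing $v_a$ by $v_a+h_a$, we get $W=f(x)+\sum_av_ay'_a$. It therefore suffices to show that the statement for $f^+=f+vy$, with new variables $v$ and $y$, implies the statement for $f$.

Put $\tilde b_f=b_f/(s+1)$ and $\tilde Z_f=((s+1)Z_f-1)/s$. Since $Z_f(0)=1$, the product $b_fZ_f$ is a polynomial if and only if $\tilde b_f\tilde Z_f$ is. Saito's Thom--Sebastiani theorem \cite{Sai94}, for the quasi-homogeneous summand $vy$, gives $\tilde b_{f^+}(s)=\tilde b_f(s+1)$.

Let $V_m(f)$ be the motivic measure of the arcs with $\ord f\ge m$, normalised by $V_0=1$. Stratifying by $\ord y$ gives
\[
V_m(f^+)=\LL^{-m}\Bigl(V_m(f)+(1-\LL^{-1})\sum_{i<m}V_i(f)\Bigr).
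\]
Forming generating series and specialising to Euler characteristics, we find
\[
1-Z_{f^+}(s)=\frac{s(s+2)}{(s+1)^2}\bigl(1-Z_f(s+1)\bigr).
\]
This says that $\tilde Z_{f^+}(s)=\tilde Z_f(s+1)$, which completes the proof.
\end{proof}

\end{document}
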